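\documentclass[12pt,oneside]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Cb}{\overline{\mathbb C}}
\newcommand{\T}{\mathbb R/\mathbb Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title[A characterization theorem]{A characterization theorem for Siegel maps and Herman maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We characterize the rational maps among the branched coverings of the sphere which have rotation domains and are postcritically finite elsewhere. Any number of cycles of rotation disks and annuli is allowed, with any periods, and the rotation numbers may be taken in the full measure class $\log a_n=O(\sqrt n)$. Such a covering is equivalent to a rational map if and only if it has no Thurston obstruction and no `persistent arc'. For these rotation numbers, this settles the realization problem left open by Wang's decomposition theorem. It extends the theorems of Zhang and Wang on a single fixed rotation domain of bounded type.
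\end{abstract}

\keywords{Siegel map, Herman map, Thurston obstruction, circle domain, David surgery}
\maketitle

\section{Introduction}

Thurston's theorem decides, from the way Jordan curves pull back, whether a postcritically finite branched covering of the sphere is equivalent to a rational map \cite{DH}. It has been extended to maps with attracting cycles \cite{CT1,ZJ} and with parabolic cycles \cite{CT2}. Less is known in the presence of rotation domains. Zhang \cite{Z1} proved that Thurston's criterion holds for maps with one fixed Siegel disk of bounded type.

Wang \cite{W} studied general \emph{Siegel maps} and \emph{Herman maps}. His decomposition theorem reduces the realization of a Herman map to that of finitely many Siegel maps. Together with Zhang's theorem, it settles the case of one fixed Herman ring of bounded type. In general, however, the resulting Siegel maps have several rotation disks, and then Thurston's criterion is false. As Wang points out, the formal mating of two complex conjugate Siegel quadratic polynomials is a counterexample. So the decomposition theorem leaves the following question.

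\begin{prob}
Which Siegel maps and Herman maps are equivalent to rational maps?
\end{prob}

We answer it for almost all rotation numbers, with no restriction on the degree, the number of cycles or the periods. Exactly one more obstruction is needed:

\smallskip
{\it Such a map is equivalent to a rational map if and only if it has neither a Thurston obstruction nor an arc which joins two boundary curves of rotation domains and keeps doing so under all pullbacks.}
\smallskip

Several special families were understood before. Yampolsky and Zakeri \cite{YZ} mated Siegel quadratic polynomials of bounded type. Lim \cite{L1} studied Herman rings of bounded type in the simplest configuration, and their degenerations. Beyond bounded type, Petersen and Zakeri \cite{PZ} treated quadratic polynomials with $\log a_n=O(\sqrt n)$. Zhang extended their result to polynomials \cite{Z4} and discussed quadratic matings \cite{Z3}.

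The work closest to our obstruction is that of Dudko and Luo \cite{DL}. They bound the geometry of Siegel maps on the boundary of a hyperbolic component of disjoint type in terms of a `pulled-off constant', which counts how long an arc between Siegel disks survives under pullback. Their bounds are uniform in the rotation numbers, but each cycle has a single critical point. A persistent arc is an arc that is never pulled off. The connecting arcs of \cite{CT2} play a similar role for parabolic cycles.

\section{Definitions and main theorems}\label{s:def}

We use the terminology of \cite{W}. Throughout, $f$ is an orientation preserving branched covering of $S^2=\Cb$ of degree $d\ge2$, with critical set $\Omega_f$.

\begin{defi}[Siegel map and Herman map]
A cycle of rotation domains is a finite family of disks or annuli, bounded by Jordan curves and permuted cyclically and conformally by $f$, whose return map is conformally conjugate to an irrational rotation. The boundary curves are called rotation circles. Each cycle of rotation circles is required to contain a critical point.

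Suppose that $f$ has rotation domains, that their closures are disjoint, and let $R_f$ be their union. Let $P=\overline{R_f}\sqcup Z$, where $Z$ is finite and $f(\Omega_f\cup P)\subset P$. Then $(f,P)$ is a Siegel map if all rotation domains are disks, and a Herman map otherwise.
\end{defi}

We orient a rotation circle $C$ as the boundary of its domain. The linearization gives a \emph{linear coordinate} $C\cong\T$, and $f$ acts by translations in these coordinates. The rotation number of $C$ is that of its first return map. Two rotation circles are \emph{opposite} if they have the same period and their rotation numbers add up to $0$ in $\T$.

\begin{defi}[C-equivalence and Thurston obstruction]
The map $(f,P)$ is c-equivalent to a rational map $R$ if $\phi\circ f=R\circ\psi$ for two homeomorphisms $\phi,\psi$ which are isotopic rel $P$ and holomorphic in $R_f$.

A Jordan curve in $S^2\setminus P$ is non-peripheral if each side contains at least two points of $P$. A multicurve $\Gamma$ is a finite set of disjoint, non-homotopic, non-peripheral curves. It is stable if every non-peripheral component of the preimage of a curve of $\Gamma$ is homotopic to a curve of $\Gamma$. Its matrix $M_\Gamma$ has entries $m_{\gamma\delta}=\sum 1/\deg(f:\gamma'\to\delta)$, summed over the components $\gamma'$ of $f^{-1}(\delta)$ homotopic to $\gamma$. A Thurston obstruction is a stable multicurve whose matrix has spectral radius at least $1$.
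\end{defi}

\begin{defi}[Persistent arc]
A joining arc is an arc whose endpoints lie on two different rotation circles and whose interior avoids $P$. A joining arc $\alpha_0$ is persistent if there are joining arcs $\alpha_1,\alpha_2,\dots$ such that $f$ maps $\alpha_{n+1}$ homeomorphically onto $\alpha_n$ for all $n\geq 0$.
\end{defi}

By homotopy lifting, persistence depends only on the homotopy class of the arc rel endpoints, and it is preserved by c-equivalence. In the counterexample mentioned above, an external ray landing on the Siegel boundary and its mirror image form a persistent arc.

Let $\mathcal E$ be the set of irrational numbers $[a_1,a_2,\dots]$ with $\log a_n=O(\sqrt n)$. It has full measure \cite{PZ}, contains all numbers of bounded type, and is invariant under $\theta\mapsto1-\theta$.

\begin{thm}[Characterization theorem]\label{main}
Let $(f,P)$ be a Siegel map or a Herman map whose rotation numbers lie in $\mathcal E$. The following are equivalent:

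1. $(f,P)$ is c-equivalent to a rational map.

2. $(f,P)$ has no Thurston obstruction and no persistent arc.

3. $(f,P)$ has no Thurston obstruction and no persistent arc between opposite rotation circles.

If the rotation numbers are of bounded type, the rational map is unique up to M\"obius conjugation.
\end{thm}

Thus Thurston's criterion holds unchanged whenever no component of $S^2\setminus P$ has two opposite boundary circles. It also holds in the following case.

\begin{thm}[One cycle of rotation domains]\label{one}
Suppose that $(f,P)$ has exactly one cycle of rotation disks or annuli, of any period, with rotation number in $\mathcal E$. Then $(f,P)$ is c-equivalent to a rational map if and only if it has no Thurston obstruction.
\end{thm}

For period one and bounded type, this is \cite[Theorem A]{Z1} for a disk and \cite[Theorem 2.11]{W} for an annulus.

The main step of the proof needs no arithmetic condition. It provides a substitute for the Blaschke product model, which can make only one rotation circle round.

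\begin{defi}[Circle model]
Let $(f,P)$ be a Siegel map and $X=S^2\setminus\overline{R_f}$. A circle model of $(f,P)$ consists of a domain $Y$ bounded by disjoint round circles, a meromorphic map $F$ defined near $\overline Y$, and homeomorphisms $\Phi,\Psi:S^2\to\Cb$, isotopic rel $P$, such that $\Phi(X)=Y$ and $\Phi\circ f=F\circ\Psi$ on $\overline X$.
\end{defi}

\begin{thm}[Existence of circle models]\label{model}
A Siegel map with arbitrary irrational rotation numbers which satisfies condition 3 of Theorem \ref{main} has a circle model.
\end{thm}

\begin{rem}
Theorem \ref{main} needs some arithmetic hypothesis, since $e^{2\pi i\theta}z+z^2$ is not always linearizable. We do not determine the optimal one, and we do not prove uniqueness beyond bounded type. The implication $1\Rightarrow2$ holds for all rotation numbers.
\end{rem}

\noindent\textbf{Strategy of the proof and organization of the paper.}
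In Section \ref{s:arc} we show that rational maps have no persistent arcs.

In Section \ref{s:pull} we approximate the rotations by periodic ones and define a pullback map on a space of circle domains. For one disk this is Zhang's symmetric construction \cite{Z1}. We also take from him the device of placing critical values at reflected marked points, and the crossing argument in Lemma \ref{circle}. For several disks there is no doubled map of the sphere. However, a quasi-conformal map between circle domains extends by reflections with the same dilatation, and this keeps the pullback map contracting.

In Section \ref{s:bound} we exclude three degenerations and prove Theorem \ref{model}. A collision of two circles produces a persistent arc, a collision on one circle contradicts the rotation, and a long annulus produces a Thurston obstruction.

In Section \ref{s:david} we turn the model into a rational map by the David version of the Douady--Ghys surgery, following \cite{PZ}. The extension into the disks adapts Yoccoz's construction given there, and the area estimate uses a comparison of consecutive scales in the spirit of \cite{Z3,Z4}. Section \ref{s:cor} treats Herman maps by means of Wang's theorem.

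\medskip
\noindent\textbf{Notations and terminologies.}
Homeomorphisms preserve orientation. A \emph{circle domain} is bounded by finitely many disjoint round circles. The \emph{width} of a curve family is the reciprocal of its extremal length. We write $a\asymp b$ if $a/b$ and $b/a$ are bounded, and call a quantity \emph{definite} if it is bounded below by a positive constant. Unless stated otherwise, distances and areas are spherical.

\section{Combination part: persistent arcs}\label{s:arc}

\begin{prop}\label{noarc}
If a Siegel map or a Herman map $(R,P)$ is rational, then it has no persistent arc.
\end{prop}

\begin{proof}
Passing to an iterate, we assume that each rotation circle is fixed and contains a critical point. Suppose that the successive lifts $\alpha_n$ join $x_n\in C$ to $y_n\in C'$. They lie in the component $Y$ of $\Cb\setminus P$ adjacent to $C$. Represent $Y$ conformally as a bounded circle domain with punctures, and let $u$ be the inverse of $R|_{C\cup C'}$ in this coordinate. By reflection, $u$ is analytic with $u'>0$ except at the critical values. After discarding finitely many arcs, no $x_n$ or $y_n$ is a critical value.

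For $x\in C\cup C'$, let $x^\eps\in Y$ be the point on the normal at $x$ at Euclidean distance $\eps$. Let $L_n(\eps,\eps')$ be the length of the hyperbolic geodesic from $x_n^\eps$ to $y_n^{\eps'}$ in the homotopy class determined by $\alpha_n$. Put
$$l_n=\lim_{\eps,\eps'\to0}\big(L_n(\eps,\eps')+\log\eps\eps'\big).$$
Fix a small $\eps_0$. Since $C\ne C'$, the geodesic from $x_n$ to $y_n$ leaves the funnels at $C$ and $C'$. So in the universal cover it passes within a bounded distance of $x_n^{\eps_0}$ and $y_n^{\eps_0}$. Hence $l_n=L_n(\eps_0,\eps_0)+O(1)$, and $l_n$ is bounded below.

The set $Y'=Y\cap R^{-1}(Y)$ covers $Y$, and $Y'\neq Y$ because $C$ contains a critical point. So the inclusion $Y'\to Y$ contracts the hyperbolic metric uniformly on compact subsets of $Y$. The lift of the geodesic defining $L_n(\eps,\eps)$ crosses a fixed compact annulus parallel to $C$. Its endpoints are asymptotic to the points at heights $u'(x_n)\eps$ and $u'(y_n)\eps$ above $x_{n+1}$ and $y_{n+1}$. Letting $\eps\to0$, we get a constant $c>0$ with
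\begin{equation}\label{gain}
l_{n+1}\le l_n+\log u'(x_n)+\log u'(y_n)-c.
\end{equation}

The critical values cut $C\cup C'$ into finitely many arcs. On each of them, $u$ is the boundary value of one holomorphic self-map of the universal cover $\mathbb D$ of $Y$, which lifts $R^{-1}$. By Julia's lemma, $\log u'$ is bounded below. As $x$ ranges over such an arc, the lifts of $x^{\eps_0}$ and $u(x)^{\eps_0}$ stay in a compact subset of $\mathbb D$. So the Schwarz lemma also gives $l_{n+1}\le l_n+O(1)$. By these two bounds, \eqref{gain} remains true when $\log u'$ is replaced by $v=\min(\log u',A)$, provided that the constant $A$ is large.

The function $v$ is bounded and has finitely many discontinuities. So its Birkhoff averages under $u$ converge uniformly on each circle to a constant. This constant is at most $0$, for otherwise an iterate of the circle homeomorphism $u$ would have derivative greater than $1$ off a finite set. Therefore $l_n\to-\infty$, a contradiction.
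\end{proof}

\section{Realization part I: pulling back circle domains}\label{s:pull}

In this section and the next, $(f,P)$ is a Siegel map satisfying condition 3 of Theorem \ref{main}. Let $D_1,\dots,D_k$ be its rotation disks, $C_i=\partial D_i$, and let $m$ be a common period. Put
$$X=S^2\setminus\overline{R_f},\qquad V=f(\Omega_f\cup Z)\cap\overline{R_f}.$$

\subsection{Auxiliary marked points}
The map $f^m$ has a critical point on $C_i$. So the component of $f^{-m}(\partial X)$ containing $C_i$ has infinitely many points in $X$. Choose a set $Z_i$ of $3+\#(V\cap D_i)$ such points. We add to $Z$ all the sets $Z_i$, together with those of their forward images which lie in $X$. This does not change $V\cap R_f$ and creates no persistent arc.

It creates no Thurston obstruction either. It suffices to consider $P'=P\cup\{z\}$ with $f(z)\in P$. Let $\Gamma'$ be a stable multicurve for $P'$, and let $\Gamma$ be the multicurve for $P$ obtained by forgetting $z$. Since $P'\subset f^{-1}(P)$, the non-peripheral lifts rel $P'$ of a curve depend only on its class rel $P$, and there are none unless this class is non-peripheral. So $\Gamma$ is stable, $M_{\Gamma'}=L\Pi$ and $M_\Gamma=\Pi L$, where $\Pi$ forgets $z$ and $L$ takes weighted lifts. The two matrices have the same spectral radius.

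From now on $Z$, $P$ and $V$ denote the enlarged sets. We keep the linear coordinates on $\partial X$, but ignore the complex structure of $R_f$ until Section \ref{s:david}. After a topological change of coordinates, each $C_i$ is round, with reflection $r_i$, and
\begin{equation}\label{refl}
V\cap D_i\subset r_i(Z_i).
\end{equation}

\subsection{Periodic approximations}
Let $Q_\infty$ be the forward orbit of $V\cap\partial X$. It is dense in $\partial X$.

\begin{lem}\label{approx}
There are maps $f_j=f\circ\eta_j$ and finite sets $Q_j\subset\partial X$ such that:

1. $\eta_j$ is isotopic to the identity through homeomorphisms which fix $Z$, preserve each $D_i$, and move the points of $\partial X$ by $o(1)$ as $j\to\infty$.

2. $Q_j$ contains $V\cap\partial X$ and meets each cycle of rotation circles in a single periodic orbit of $f_j$. Every $x\in Q_\infty$ satisfies $x\in Q_j$ and $f_j(x)=f(x)$ for all large $j$.

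3. The rotation numbers of $f_j^m$ on two rotation circles never add up to $0$.
\end{lem}

\begin{proof}
In each orbit of $f|_{\partial X}$ meeting $V$, take a finite segment which contains its points of $V$ and their first $j$ images. In the linear coordinates, replace the rotation number of each cycle by a very close fraction $a/q$. Use large primes $q$, different for different cycles, so that 3 holds. Call the resulting periodic map $\varrho$, and choose one orbit of $\varrho$ in each cycle of circles. If the approximation is good enough, a homeomorphism $\kappa$ of $\partial X$ close to the identity sends our segments equivariantly into these orbits. Let $Q_j$ be the preimage of these orbits under $\kappa$. Define $\eta_j$ on $\partial X$ by $f\circ\eta_j=\kappa^{-1}\circ\varrho\circ\kappa$, and extend it with support in thin collars.
\end{proof}

\subsection{The pullback map}
Fix $g=f_j$ and $Q=Q_j$. A \emph{marking} is a homeomorphism $\phi$ from $\overline X$ onto the closure of a circle domain. Let $\mathcal T$ be the space of markings modulo M\"obius maps and isotopy rel $Z\cup Q$. By Koebe's circle domain theorem, $\mathcal T$ is the Teichm\"uller space of the bordered surface $(\overline X,Z\cup Q)$, that is, the symmetric part of the Teichm\"uller space of its double. We write $d_{\mathcal T}$ for its metric.

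Every marking extends to $S^2$ by repeated reflections. By \eqref{refl}, isotopic markings have extensions which are isotopic rel $Z\cup V\cup Q$, through maps respecting the circles. A $K$-quasi-conformal map between circle domains extends in this way to a $K$-quasi-conformal map of the sphere. To see this, extend its Beltrami coefficient by reflections, solve the Beltrami equation, and use the uniqueness in Koebe's theorem.

Given $\tau=[\phi]$, write $\phi\circ g=R\circ\widetilde\psi$, with $R$ rational and $\widetilde\psi$ a homeomorphism. Let $\iota$ map $\widetilde\psi(X)$ conformally onto a circle domain, and put
$$\psi=\iota\circ\widetilde\psi,\qquad\sigma(\tau)=[\psi],\qquad F=R\circ\iota^{-1}.$$
Lifting isotopies shows that $\sigma:\mathcal T\to\mathcal T$ is well defined. We have $F\circ\psi=\phi\circ g$ on $\overline X$. The map $F$ has valence at most $d$ and its critical values lie in $\phi(Z\cup V)$. It maps boundary circles homeomorphically onto boundary circles, so it extends across them by reflection. When the marking is clear, we write $X,Z,V,C_i$ for their images under it.

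\begin{lem}\label{contract}
The map $\sigma$ does not increase $d_{\mathcal T}$, and some iterate $\sigma^N$ strictly decreases the distance between any two distinct points.
\end{lem}

\begin{proof}
Let $\chi$ be the Teichm\"uller map from $\tau$ to $\tau'\ne\tau$, with quadratic differential $q$. Extend $\chi$ to the sphere, and $q$ to the complement of the limit set of the reflection group. The lift $\chi_1$ of $\chi$ maps $\sigma(\tau)$ to $\sigma(\tau')$ and has the same dilatation. This proves the first claim.

If the distance does not decrease, then $\chi_1$ is the Teichm\"uller map. The limit set is totally disconnected, so $F^*q$ is a constant multiple of the differential of $\chi_1$ on all of $X$. In particular it is integrable there. For $k\ge2$ this is impossible: $F(X)\supset D_1$, and $D_1$ contains infinitely many reflected copies of $X$, all of the same $|q|$-area.

For $k=1$, the map $F$ extends to a rational map of degree $D=2d-1$ with a critical point of local degree at least $3$ on the circle. So the local degrees at its critical points add up to at most $4D-5$. If $q$ has $n\ge4$ poles, then $F^*q$ has at least $Dn-(4D-5)>n$ poles. There are at most $2\#Z+\#Q$ poles, so the distance cannot be preserved for more than this number of steps.
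\end{proof}

\begin{lem}\label{fixed}
If an orbit $\tau_n=\sigma^n(\tau_0)$ is bounded in moduli space, then $\sigma$ has a fixed point.
\end{lem}

\begin{proof}
There are only finitely many coverings of degree $d$ with given critical values. So, as in \cite{DH}, the mapping classes $h$ whose extensions lift under $g$ to homeomorphisms $h^*$ fixing $Z\cup\partial X$ contain a subgroup of finite index. They satisfy $\sigma\circ h=h^*\circ\sigma$. Let $H$ be a subgroup of finite index whose elements can be lifted $N$ times.

Along a subsequence there are $h_n\in H$ with $h_n^{-1}\tau_n\to\tau$ and $h_n^{-1}\tau_{n+1}\to\tau'$. The numbers $d_{\mathcal T}(\tau_n,\tau_{n+1})$ decrease to a limit, which equals both $d_{\mathcal T}(\tau,\tau')$ and $d_{\mathcal T}(\sigma^N\tau,\sigma^N\tau')$. By Lemma \ref{contract} it is $0$. Hence
$$d_{\mathcal T}(\tau,h_n^{-1}h_n^*\sigma\tau)=d_{\mathcal T}(h_n\tau,\sigma h_n\tau)\to0.$$
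Orbits of the mapping class group are closed and discrete, so $h_n\tau$ is fixed for large $n$.
\end{proof}

\subsection{Clean disks}
A Jordan disk $U$ is \emph{clean} at a boundary circle $C$ if it is symmetric in $C$, meets $C$ in an arc containing at most one point of $V$, and avoids $Z$ and the closed disks bounded by the other circles.

\begin{lem}\label{clean}
Let $U$ be clean at $F(C_i)$, and extend $F$ to $\overline X\cup r_i(\overline X)$ by reflection. Every component of $F^{-1}(U)$ is a disk, mapped properly onto $U$ with at most one critical point. Exactly one component meets $C_i$. It is symmetric and avoids $Z$ and the other closed disks.
\end{lem}

\begin{proof}
The boundary of $\overline X\cup r_i(\overline X)$ is mapped outside $U$, which gives properness. By symmetry and \eqref{refl}, the set $Z\cup V$ and its reflection meet $U$ in at most one point $v$, and $v\in F(C_i)$. So each component is a disk with a single preimage of $v$. For the component meeting $C_i$, this preimage lies on $C_i$. Since $F(Z)\subset Z\cup V$, that component avoids $Z$.
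\end{proof}

\section{Realization part II: bounded geometry}\label{s:bound}

We treat two kinds of sequences $(\tau_n)$ at the same time.

(I) $g=f_j$ is fixed and $\tau_n=\sigma^n(\tau_0)$. Put $Q_*=Q_j$ and $\tau_n^-=\tau_{n-1}$. Here $j$ is so large that no two adjacent points of $Q_j$ lie in $V$, and each circle contains more than $2(\#Z+k)+2$ points of $Q_j$.

(II) $\tau_n$ is a fixed point of the pullback map of $f_n$. Put $g=f$, $Q_*=Q_\infty$ and $\tau_n^-=\tau_n$.

In both cases $\tau_n$ is the pullback of its \emph{predecessor} $\tau_n^-$, and the distance between them is bounded. If a quantity is unbounded along the sequence, we can pass to a subsequence of \emph{records}. Along it the quantity tends to infinity, and its value at $\tau_n$ is at least its value at every iterated predecessor.

\begin{prop}\label{bounded}
For every finite $Q'\subset Q_*$, the sequence $\tau_n$ is bounded in the moduli space of $(\overline X,Z\cup Q')$.
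\end{prop}

\subsection{Two circles do not collide}
The annulus between two boundary circles $C,C'$ of a circle domain is a flat cylinder $\T\times(0,\eps)$. We call $\eps$ the \emph{height} of the pair. The coordinate $w=s+iy$ on the cylinder is a logarithm of a M\"obius coordinate, so it extends to the sphere minus two points. When $\eps$ is small, each of the other disks has diameter $O(\eps)$ in this coordinate.

Let $\eps'$ be the height of $(C,C')$ in $\sigma(\tau)$, and $\eps$ the height of $(f(C),f(C'))$ in $\tau$. Call $s\in\T$ \emph{good} if the vertical $\{s\}\times[0,\eps]$ avoids $Z\cup V$ and the other closed disks, and has a lift under $F$ joining $C$ to $C'$. This lift is unique. Let $\mathcal G$ be the set of good $s$. The constants below do not depend on $Q$.

\begin{lem}\label{neck}
1. We have $1/\eps'\le|\mathcal G|/\eps+O(1+\eps^{-1/2})$.

2. Suppose that along a sequence $\eps'\to0$ and $\limsup\eps'/\eps\le1$. Then $\eps'/\eps\to1$. Outside a set of measure $o(1)$, the number $s$ is good and its lift has length at most $2\eps'$. Moreover, $F|_C$ and $F|_{C'}$ are uniformly $o(1)$-close to one and the same translation of $\T$.
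\end{lem}

\begin{proof}
1. The verticals of the source cylinder which avoid the other disks form a family in $X$ of width $1/\eps'-O(1)$. This width is at most $d/\eps$, so we may assume that $\eps$ is small. Put $\delta=\sqrt\eps$. Let $N\subset\T$ be the $2\delta$-neighborhood of the projection of $Z\cup V$ and of the other disks. Then $|N|=O(\delta)$.

Consider the metric $\varrho\,|F^*dw|$ on the source. Here $\varrho=1/\eps$ on the good lifts and on $F^{-1}(N\times[0,\eps])$, $\varrho=1/\delta$ on the rest of $F^{-1}\{|y|\le\delta\}$, and $\varrho=0$ elsewhere. Its area is at most $|\mathcal G|/\eps+O(1/\delta)$. It suffices to show that every curve $\gamma$ in $X$ from $C$ to $C'$ has length at least $1$.

Let $S$ be the square of side $2\delta$ centered at the starting point of $F(\gamma)$. If $F(\gamma)$ leaves $S$, we are done. Suppose that it stays in $S$. If $S$ meets $Z\cup V$ or another disk, then $F(\gamma)$ crosses $N\times[0,\eps]$. Otherwise $S$ lifts univalently under $R$, and the lift containing $\gamma$ meets both $C$ and $C'$. Then all verticals in $S$ are good, and $\gamma$ crosses the union of their lifts. In both cases the length is at least $1$.

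2. By 1, we have $|\mathcal G|\to1$ and $\eps'/\eps\to1$. Let $L(s)\ge\eps'$ be the length of a good lift in the source cylinder. By the Cauchy--Schwarz inequality, the lifts over a set $E\subset\mathcal G$ fill an area of at least $\eps^{-1}\int_EL^2\,ds$. The total area is $\eps'$, so $L\le2\eps'$ outside a set of measure $o(1)$.

Let $I\subset\T$ be an arc and $I'$ its preimage in $C$. The short lifts over $I$ lie over the $2\eps'$-neighborhood of $I'$. Comparing areas gives $|I'|\ge|I|-o(1)$. The same holds for the complementary arc, so $F|_C$ is $o(1)$-close to a translation. So is $F|_{C'}$, and a single short lift shows that the two translations differ by $o(1)$.
\end{proof}

\begin{lem}\label{noneck}
The heights of all pairs of circles are definite.
\end{lem}

\begin{proof}
Otherwise take records for the largest reciprocal height, attained by a fixed pair $(C,C')$. Lemma \ref{neck}(2) applies successively to the pairs $(f^i(C),f^i(C'))$ in the iterated predecessors.

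\emph{Case} (I). Compose the $m$ boundary maps from $\tau_n$ to $\tau_{n-m}$ with the Teichm\"uller map back to $\tau_n$. The latter is a $K$-quasi-conformal map between thin cylinders of asymptotically equal heights, with $K$ bounded. Normalized $K$-quasi-conformal self-maps of a strip form a compact family, so they distort distances larger than the height by a bounded factor. Hence, along a subsequence, the resulting self-maps of $C$ and $C'$ converge in the coordinate $s$ to the same homeomorphism of $\T$. They agree with $g^m$ on $Q_j$, and $s$ orients $C$ and $C'$ oppositely. By continuity of the rotation number, this contradicts Lemma \ref{approx}(3).

\emph{Case} (II). Write $\tau_n=[\phi_n]$, with self-map $F_n$. In the coordinate $s$, the map $F_n^m$ is $o(1)$-close on both circles to one translation. By continuity of the rotation number, this translation converges to the irrational rotation given by $f^m$. Normalize $s$ at one point of $Q_\infty\cap C$ and pass to a subsequence. Then $s\circ\phi_n$ converges along a dense orbit on each circle. By monotonicity it converges uniformly to linear coordinates on $C$ and $C'$, with opposite orientations. The same holds for each pair $(f^i(C),f^i(C'))$.

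Let $p$ be the period of $C$, and suppose $f^p(C')\ne C'$. Then the disk bounded by $f^p(C')$ lies in the thin cylinder of $(C,C')$. On $C$, the measure $ds$ of the pair $(C,f^p(C'))$ is harmonic measure seen from a point of this disk, so it concentrates near one point. This contradicts its convergence to the linear measure. So $f^p(C')=C'$, and by symmetry the periods agree. Lemma \ref{neck}(2) now shows that $C$ and $C'$ are opposite.

It remains to find a persistent arc. Let $\Sigma$ be the disjoint union of $p$ copies of $\T$, one for each pair. A point $t\in\Sigma$ is the limit coordinate of two points $x(t),y(t)$, one on each circle of its pair. There is a bijection $T$ of $\Sigma$, a translation on each component, with $f(x(t))=x(Tt)$ and $f(y(t))=y(Tt)$. Passing to a subsequence, let $\Theta\subset\Sigma$ be the finite set of limit positions of $Z$, of $V\cap\partial X$ and of the other disks. In each component $J$ of $\Sigma\setminus(\Theta\cup T^{-1}\Theta)$ take the middle third $J_0$. In each component $I$ of $\Sigma\setminus\Theta$ take a compact arc $I_0$, so large that the interiors of these arcs cover all $\overline{J_0}$ and $T(\overline{J_0})$.

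For large $n$ and $t\in I_0$, the preimage under $\phi_n$ of the vertical at $t$ is a joining arc with ends $o(1)$-close to $x(t)$ and $y(t)$. Slide the ends to these points. Sliding further, we obtain a continuous family of joining arcs $\alpha(t)$ from $x(t)$ to $y(t)$, for all $t\in I$.

By Lemma \ref{neck}(2), each $J_0$ contains a point $t$ such that the vertical at $Tt$ lifts to an arc crossing the cylinder $o(1)$-close to the vertical at $t$. The isotopy rel $Z\cup Q_n$ between $\phi_n$ and its pullback moves boundary points by $o(1)$, and so does the isotopy from $\eta_n$ to the identity. Hence $\alpha(Tt)$ has a lift under $f$ which is homotopic to $\alpha(t)$ with the ends moving by $o(1)$. Both arcs end at $x(t)$ and $y(t)$, so they are homotopic rel endpoints.

Fix one $n$ for which this holds in every $J_0$. No critical value occurs as an endpoint over $T(J)$, so by continuity it holds for all $t\in J$. If the backward orbit of $t$ avoids $\Theta$, then $\alpha(t)$ is a persistent arc between opposite circles. This contradicts our assumption.
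\end{proof}

\subsection{The geometry near one circle}
To \emph{normalize at} $C=\partial D$ means to send three chosen points of $Q_*\cap C$ to $1,i,-1$. By Lemma \ref{noneck}, the other disks have bounded hyperbolic diameter in $\Cb\setminus\overline D$.

\begin{lem}\label{circle}
In the normalization at $C$, any two points of $Q_*\cap C$ stay a definite distance apart, and $Z$ and the other disks stay a definite distance from $C$.
\end{lem}

\begin{proof}
All arcs below are closed and have endpoints in $Q_*$. We pass to subsequences freely. Call two disjoint arcs $J,J'\subset C$ \emph{pinched} if the width of the curves joining them in $D$ tends to infinity. Since $\tau_n$ and $\tau_n^-$ are a bounded distance apart, this means the same for both.

If $J,J'$ are pinched, then in a half-plane coordinate outside $D$ they are joined by the semicircles $|z|=t$, $1<t<L$, with $L\to\infty$. Each other disk blocks a bounded range of $\log t$. So the width of the curves joining $J$ and $J'$ in $X$ tends to infinity. The map $F$ has bounded valence, and the width between two arcs of a circle in the sphere is twice the width in the disk. Hence $g(J),g(J')$ are pinched.

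By subadditivity of width we may assume that $J,J'$ are gaps of $Q_j$ in case (I), and are short compared with their linear distance in case (II). Some iterate of $g$ then shifts them to a pair which alternates with $J,J'$ on $C$. The product of the widths of two alternating pairs is at most $1$. So there are no pinched pairs. The cross-ratio of any four points of $Q_*\cap C$ therefore stays in a compact set, which proves the first claim.

Call an arc \emph{bad} if its distance to $Z$ or to another disk tends to $0$. Again this means the same for $\tau_n$ and $\tau_n^-$. Let $J$ be a gap in case (I), or a short arc in case (II), so that $g(J)$ contains at most one point of $V$. Suppose that $g(J)$ stays a definite distance from $Z$ and the other disks. By the first claim it has a clean neighborhood $U$, with $U\cap V\subset g(J)$, such that $U\setminus g(J)$ has definite modulus and $U$ omits two given points of $g(Q_*\cap C)$. Let $U'\supset J$ be the pullback given by Lemma \ref{clean}. Then $U'\setminus J$ has definite modulus, and both $J$ and $\Cb\setminus U'$ have definite diameter. So they are a definite distance apart, and $J$ is not bad.

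Thus the images of such a bad arc are bad. If there were a bad arc, we would get more than $\#Z+k$ disjoint bad arcs on $C$. They stay a definite distance apart. But a point of $Z$ can approach only one of them, and the same is true of a disk of bounded hyperbolic diameter. This contradiction proves the second claim.
\end{proof}

\subsection{Closed curves}
For a non-peripheral curve $\gamma\subset X\setminus Z$, let $W_\tau(\gamma)$ be the supremum of the moduli of annuli in $X\setminus Z$ homotopic to $\gamma$, for the structure $\tau$. Distinct classes with large $W_\tau$ have disjoint representatives.

\begin{lem}\label{curves}
The numbers $W_n=\sup_\gamma W_{\tau_n}(\gamma)$ are bounded.
\end{lem}

\begin{proof}
\emph{Step 1: an inequality.} In the sphere of $\tau_n^-$, let $E$ consist of $Z\cup V$ and three points of $Q_*$ on each circle. A short closed geodesic $\delta$ of $\Cb\setminus E$, of length $l(\delta)$, is homotopic to a round annulus $A_\delta\subset\Cb\setminus E$ of modulus $\pi/l(\delta)-O(1)$.

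We may assume that $A_\delta$ avoids all the circles. Indeed, in the normalization at $C$, one complementary disk of $A_\delta$ has definite size. After a bounded modulus is removed, $A_\delta$ and the other complementary disk form a very small set which contains two points of $E$. By Lemma \ref{circle} and \eqref{refl}, this set misses $C$. We represent $\delta$ by the core of $A_\delta$. It lies in $X$ or in some $D_i$.

We now argue as in \cite[\S7]{DH}. Take an annulus in the class $\gamma$ for $\tau_n$, viewed in the source sphere of $R$, and cut it along the concentric circles through the points of $R^{-1}(E)$. This gives a bounded number of non-homotopic, non-peripheral annuli in $\Cb\setminus R^{-1}(E)$. Each one of large modulus is homotopic to a lift $\gamma'$ of some short geodesic $\delta$, and its modulus is at most $\pi/(l(\delta)\deg(\gamma'\to\delta))$. The curve $\gamma'$ misses the circles and has marked points of $\overline X$ on both sides. So it lies in $X$, and it is homotopic to $\gamma$ in $X\setminus Z$. Therefore
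\begin{equation}\label{thurston}
W_{\tau_n}(\gamma)\le\sum_\delta\sum_{\gamma'\sim\gamma}\frac{\md A_\delta}{\deg(f:\gamma'\to\delta)}+O(1).
\end{equation}
By Lemma \ref{approx}(1), we may use lifts under $f$ here in place of lifts under its approximation.

If $\delta\subset X$, then $\md A_\delta\le W_{\tau_n^-}(\delta)$. If $\delta\subset D_i$, then by \eqref{refl} the annulus $r_i(A_\delta)$ separates $C_i$ from two points of $Z_i$. Cut it through the points of $E$ and trim the longest piece as above. We obtain a curve $\delta^*\subset X\setminus Z$ which separates $C_i$ from a point of $Z_i$ and satisfies $\md A_\delta=O(1+W_{\tau_n^-}(\delta^*))$.

\emph{Step 2: the dominant curves.} Suppose that $W_n$ is unbounded, and take records. After passing to a subsequence, there are non-empty multicurves $\Gamma_n$ such that $W_{\tau_n}\asymp W_n$ on $\Gamma_n$ and $W_{\tau_n}=o(W_n)$ on all other curves. The same estimates hold for each fixed iterated predecessor, since it lies at a bounded distance. Lifting divides moduli by at most $d$, so $\Gamma_n$ is stable for large $n$.

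By \eqref{thurston}, each curve of $\Gamma_n$ is homotopic to a lift of a curve of $\Gamma_n$, or to a lift of a curve in some $D_i$. Lifts of the second kind avoid $f^{-l}(\partial X)$ for every $l$. By induction on $l$, each curve of $\Gamma_n$ is homotopic in $X\setminus Z$ to a curve avoiding $f^{-l}(\partial X)$. Taking $l=m$, we see that no curve of $\Gamma_n$ separates $C_i$ from a point of $Z_i$. So no $\delta^*$ belongs to $\Gamma_n$, and the curves $\delta\subset D_i$ contribute only $o(W_n)$ to \eqref{thurston}.

There are finitely many possible matrices $M_{\Gamma_n}$, so we may assume that all of them equal $M$. Let $v_i$ be a limit of the vectors $(W_\tau(\gamma)/W_n)_{\gamma\in\Gamma_n}$, where $\tau$ is the $i$-th predecessor of $\tau_n$. Then $\|v_i\|_\infty\le1=\|v_0\|_\infty$ and $v_i\le Mv_{i+1}$. Hence $\|M^i\|_\infty\ge1$ for all $i$, and $\Gamma_n$ is a Thurston obstruction of $f$. This contradicts our assumption.
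\end{proof}

\begin{proof}[Proof of Proposition \ref{bounded}]
Normalize at $C_1$ and pass to a subsequence along which all disks and marked points converge. By Lemma \ref{noneck}, the disks which do not shrink to points have disjoint limits. For such a disk $D_i$, Lemma \ref{circle} shows that the pair $D_1,D_i$ is also non-degenerate in the normalization at $C_i$. So the two normalizations differ by a bounded M\"obius map. By Lemma \ref{circle} again, no marked points collide on $C_i$, and nothing else approaches $C_i$. If a disk shrank to a point or two points of $Z$ collided, the limit point would thus be surrounded by non-peripheral annuli of unbounded modulus in $X\setminus Z$. Lemma \ref{curves} excludes this.
\end{proof}

\subsection{Proof of Theorem \ref{model}}
By Proposition \ref{bounded} in case (I) and Lemma \ref{fixed}, the pullback map of $f_n$ has a fixed point for all large $n$. So there are markings $\phi_n,\psi_n:\overline X\to\overline{Y_n}$, isotopic rel $Z\cup Q_n$, with $F_n\circ\psi_n=\phi_n\circ f_n$. By case (II), we may assume that $Y_n$ converges to a circle domain $Y$, and that $\phi_n$ converges on $Z\cup V\cup Q_\infty$ to an injective map $h$.

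Choose $(1+o(1))$-quasi-conformal maps $\chi_n\to\mathrm{id}$ of the sphere with $\chi_n(Y_n)=Y$ and $\chi_n\circ\phi_n=h$ on $Z\cup V$. There are finitely many coverings of degree $d$ branched over $h(Z\cup V)$. Each has finitely many subdomains bounded by lifts of $\partial Y$. So along a subsequence
$$\chi_n\circ F_n=F\circ\chi_n',$$
where $F$ is a fixed meromorphic map on a fixed circle domain, $\chi_n'$ is $(1+o(1))$-quasi-conformal, and $\chi_n'\circ\phi_n|_Z$ is independent of $n$. A subsequence of $\chi_n'$ converges to a M\"obius map. After a change of the source coordinate, $F$ is defined near $\overline Y$, $\chi_n'\to\mathrm{id}$, and $\chi'_n\circ\phi_n=h$ on $Z$.

On $Q_\infty$ we get $h\circ f=F\circ h$, and $h$ preserves cyclic order. So the return maps of $F$ on $\partial Y$ are analytic homeomorphisms with irrational rotation numbers. By Yoccoz's theorem \cite{Y}, such maps are topologically conjugate to rotations. Hence $h|_{Q_\infty}$ extends to a conjugacy $h:\partial X\to\partial Y$, and $\Phi_n=\chi_n\circ\phi_n$ converges to $h$ uniformly on $\partial X$.

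Put $\Psi_n=\chi_n'\circ\psi_n\circ\eta_n^{-1}$, so that $\Phi_n\circ f=F\circ\Psi_n$ on $\overline X$. The maps $\Phi_n$ and $\Psi_n$ are isotopic on $\overline X$ rel $Z$, with boundary points moving by $o(1)$. Fix a large $n$. Deform $\Phi_n$ rel $Z\cup V$, preserving the circles and moving their points only slightly, to a map $\Phi$ with $\Phi=h$ on $\partial X$. Lifting this deformation changes $\Psi_n$ into a map $\Psi$ with $\Phi\circ f=F\circ\Psi$. Since $F$ is injective on $\partial Y$, also $\Psi=h$ on $\partial X$.

In the resulting isotopy between $\Phi$ and $\Psi$, boundary points travel along small loops. These loops are null-homotopic in the circles, so the isotopy can be taken rel $Z\cup\partial X$. Setting $\Psi=\Phi$ on $R_f$ completes the circle model. \qed

\section{Analytic part: David surgery}\label{s:david}

In this section we prove:

\begin{thm}\label{siegel}
A Siegel map with rotation numbers in $\mathcal E$ which satisfies condition 3 of Theorem \ref{main} is c-equivalent to a rational map.
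\end{thm}

We work with the model just constructed, and write $C_i,D_i,Z,V$ for their images under $\Phi$. Relation \eqref{refl} passes to the limit, so Lemma \ref{clean} applies to $F$.

\subsection{Real bounds}
Let $C=\partial D$ be a boundary circle, of period $p$ and rotation number $\theta=[a_1,a_2,\dots]$. The return map $T=F^p|_C$ is an analytic homeomorphism with at least one critical point. Let $q_n$ be the denominators of the convergents of $\theta$, and let $\theta_n$ be the distance from $q_n\theta$ to $\mathbb Z$. An orbit segment of length $q_n$ cuts $C$ into gaps whose linear lengths lie between $\theta_{n-1}$ and $2\theta_{n-1}$.

We write $x+t$ for translation in the linear coordinate, and $\ell_n(x)$ for the spherical length of $[x-\theta_n,x+\theta_n]$. Let $\delta_n(x)$ be the linear distance from $x$ to the critical set of $T^{q_n}$. We use the following known estimates, whose constants depend only on $T$.

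(R1) The arcs $[x-\theta_n,x]$ and $[x,x+\theta_n]$ have comparable lengths.

(R2) $\ell_{n+1}(c)\asymp\ell_n(c)$ for every critical point $c$ of $T$.

(R3) $\ell_n(x)\asymp\ell_{n-1}(x)\,(1+\delta_n(x)/\theta_n)^{-2}$.

The first two are the real bounds of Herman and \'Swi\c{a}tek; see \cite[Lemma 3.3 and Theorem 3.1]{EF}. The third restates the geometry of critical spots and bridges in \cite[\S4]{EF}. Namely, a fundamental domain of $T^{q_n}$ next to a critical point of $T^{q_n}$ has length $\asymp\ell_{n-1}$. If $l$ fundamental domains lie between two consecutive critical points, then the $i$-th has length $\asymp\ell_{n-1}/\min(i,l+1-i)^2$, by Yoccoz's inequality.

Since $\theta_{n+2}<\theta_n/2$, (R1) gives $\lambda<1$ such that
\begin{equation}\label{decay}
\ell_{n+j}(x)=O(\lambda^j\ell_n(x)).
\end{equation}

\subsection{Extension into the disks}

\begin{lem}\label{extend}
If $\theta\in\mathcal E$, the linear coordinate of $C$ extends to a homeomorphism $H:\overline D\to\overline{\mathbb D}$ which is locally quasi-conformal in $D$, with dilatation $K_H(z)=O(1+|\log\dist(z,C)|)$.
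\end{lem}

\begin{proof}
\emph{Step 1: piecewise M\"obius maps.} For an interval $I=[a,b]$ and $\omega\le\pi/4$, let $\Lambda_\omega(I)$ be the lens in the upper half-plane between $I$ and the circular arc meeting it at angle $\omega$. Let $\varphi$ be an increasing homeomorphism of $I$ with at most $N$ M\"obius pieces and $|\log\varphi'|\le L$, where $L\ge1$. We claim that $\varphi$ extends to a self-map of $\Lambda_\omega(I)$ which is the identity on the circular arc and has dilatation $O(L^2)$. The constant depends on $N$ and $\omega$.

Let $\varphi_0$ be the increasing M\"obius self-map of $I$ which agrees with $\varphi$ at one break point, or $\varphi_0=\varphi$ if there is none. In the coordinate $\log\frac{z-a}{b-z}$ the lens is a strip, and $\varphi_0$ is a real translation of length $O(L)$. On $\Lambda_\omega(I)\setminus\Lambda_{\omega/2}(I)$, interpolate linearly between $\varphi_0$ and the identity. This shear has dilatation $O(L^2)$. The break point divides $I$ into $I_1$ and $I_2$. By induction on $N$, the map $\varphi_0^{-1}\circ\varphi$ extends to the two lenses $\Lambda_{\omega/2}(I_i)$. Extend it by the identity to the rest of $\Lambda_{\omega/2}(I)$, and compose with $\varphi_0$. This proves the claim.

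\emph{Step 2: cells.} Use half-cylinder coordinates $(x,y)$ near the boundaries of both disks. Let $O_n$ consist of the first $q_n$ points of a fixed orbit. Let $h_n$ be the piecewise affine map which agrees with the linear coordinate on $O_n$. By (R1) there are uniformly Lipschitz functions $w_n\asymp\ell_{n-1}$. Put $y_n=\min_{j\le n}\lambda^{n-j}w_j$. These functions are uniformly Lipschitz, $y_{n+1}\le\lambda y_n$, and $y_n\asymp\ell_{n-1}$ by \eqref{decay}.

For a gap $I$ of $O_n$, consider the cell $\{x\in I,\ y_{n+1}(x)\le y\le y_n(x)\}$. Identify it with the unit square by the map which is affine in $x$ and affine on each vertical. This map is uniformly quasi-conformal. Make the same construction for the rigid rotation. It suffices to find, for each cell, a self-map of the square which is the identity on the top and the sides, and is the rescaled map $h_{n+1}|_I$ on the bottom. These maps fit together along the edges.

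By (R3), the derivative of $h_{n+1}^{-1}$ over $I$ is comparable to a constant times $(1+\delta_n/\theta_n)^{-2}$. The gap contains a bounded number of critical points of $T^{q_n}$. So this function is the derivative of a piecewise M\"obius map with a bounded number of pieces. Thus, after rescaling, $h_{n+1}^{-1}=\beta\circ\varphi$, where $\beta$ is uniformly bi-Lipschitz and $\varphi$ is as in Step 1 with $L=O(1+\log a_{n+1})$. Extend $\beta$ by linear interpolation, and $\varphi$ by Step 1. The dilatation on the cell is then $O(1+\log^2a_{n+1})=O(n)$. The cell lies within $O(\lambda^n)$ of $C$, which gives the estimate. On the remaining central disk we take any quasi-conformal extension.
\end{proof}

\subsection{An area estimate}
Let $\mathcal B=Y\cap F^{-1}(\bigcup D_i)$. For $E\subset Y$ put
$$\nu(E)=\sum_{N\ge0}\area\big((F|_Y)^{-N}(E)\big).$$
An orbit of $F|_Y$ visits $\mathcal B$ at most once, so $\nu(\mathcal B)<\infty$. All inverse branches are univalent on simply connected subdomains of $Y\setminus Z$. By Koebe's distortion theorem, the density of $\nu$ therefore satisfies a Harnack inequality, and it is locally bounded in $Y\setminus Z$.

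We also use the standard distortion estimate for maps of bounded degree. Let $\Delta\Subset\Delta^+$ be round disks with a definite modulus between them. Let $U^+\to\Delta^+$ be a proper holomorphic map of bounded degree, where $U^+$ is a disk whose complement has definite diameter. Then a component $U$ of the preimage of $\Delta$ has bounded hyperbolic diameter in $U^+$. By the theorems of Koebe and Schwarz:

(D) $U^+$ contains a neighborhood of $U$ of radius $\asymp\diam U$. A continuum in $U$ whose image has diameter $\asymp\diam\Delta^+$ has diameter $\asymp\diam U$.

\begin{lem}\label{area}
The density of $\nu$ belongs to $L^b(\mathcal B)$ for some $b>1$.
\end{lem}

\begin{proof}
We need only consider the points of $\overline{\mathcal B}$ in $Z\cup\partial Y$. A point $z_0\in Z\cap\overline{\mathcal B}$ is not periodic. So on each pullback of a small disk about $z_0$, the map $F^N-z_0$ is the $e$-th power of a univalent map, with $e$ at most some constant $e_0$. By Koebe's theorem, the density is $O(|z-z_0|^{2/e_0-2})$.

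A point $c\in C\cap\overline{\mathcal B}$ is a critical point of $F$. Near $c$, the set $\mathcal B$ contains a sector and lies in a non-tangential sector. Put $\ell_n=\ell_n(c)$. For large $n$, choose round disks $B_n\subset\mathcal B$ whose radii and distances to $c$ and to $C$ are all $\asymp\ell_n$. Fix a small $\kappa>0$. Let $U_n$ be the set of points of $Y$ within $\kappa\ell_n$ of $C$ whose projection to $C$ lies in $[c-4\theta_n,c+4\theta_n]$. Let $E_n$ be the set of points whose orbits visit $U_n$. We claim that
\begin{equation}\label{cover}
\area(E_n)=O(\nu(B_n)).
\end{equation}
We have $\nu(B_n)=\sum_\xi\area\xi(B_n)$, where $\xi$ runs over the inverse branches of all iterates on a fixed half-disk at $c$. The sets $\xi(B_n)$ have bounded shape. So it suffices to find, for each $z\in E_n$, a branch $\xi$ with
\begin{equation}\label{near}
\dist(z,\xi(B_n))=O(\diam\xi(B_n)).
\end{equation}

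Let $N$ be the time of the first visit of $z$ to $U_n$. Put $z_j=F^{N-j}(z)$, and let $x$ be the projection of $z_0$ to $C$. For $i=1,2,3$, let $\Delta^i$ be the symmetric round disk which meets $C$ in $(x-i\theta_n,x+i\theta_n)$. For large $n$ these disks are clean. By (R1) they have size $\asymp\ell_n$ and are nested with definite moduli, and $z_0\in\Delta^1$ if $\kappa$ is small. Let $\Delta^i_j\ni z_j$ be their pullbacks. Choose a multiple $r$ of $p$, with $0<r\le pq_{n+1}$, such that $T^{-r/p}(x)\in[c-\theta_n,c+\theta_n]$.

By Lemma \ref{clean}, the pullbacks are clean as long as they meet $\partial Y$, and their critical points then lie on $\partial Y$. For $j\le r$ their traces on $\partial Y$ have bounded overlap, so these steps contribute a bounded degree. Once a pullback misses $\partial Y$, it and all later ones lie in $Y$. Their critical points belong to a single orbit which lands on $\partial Y$, and this orbit meets each critical point at most once. So all these steps together also contribute a bounded degree. There are two cases.

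\emph{Case 1: $N\le r$, or $\Delta^2_r$ misses $\partial Y$.} Then $F^N:\Delta^2_N\to\Delta^2$ has bounded degree. Let $\xi$ be the branch with $\xi(z_0)=z$. Take a round disk $B\subset\Delta^1\cap Y$ whose radius and distance to $C$ are $\asymp\ell_n$. By (D), $\diam\xi(B)\asymp\diam\Delta^1_N$. The disks $B$ and $B_n$ are a bounded hyperbolic distance apart in the half-disk, so Koebe's theorem gives \eqref{near}.

\emph{Case 2: $N>r$ and $\Delta^2_r$ meets $C$.} Then $F^r:\Delta^3_r\to\Delta^3$ has bounded degree. The trace of $\Delta^3_r$ lies in $[c-4\theta_n,c+4\theta_n]$, and the trace of $\Delta_r^2$ has length $\asymp\ell_n$. By (D), $\diam\Delta^2_r\asymp\ell_n$, and $\Delta^3_r$ contains the disk of radius $\kappa'\ell_n$ about $z_r$. Here $\kappa'$ is independent of $\kappa$, and we take $\kappa<\kappa'$. If $z_r$ were within $\kappa\ell_n$ of $C$, it would lie in $U_n$, contrary to the choice of $N$. So $z_r$ is a bounded hyperbolic distance from $B_n$ in the half-disk. The branch sending $z_r$ to $z$ satisfies \eqref{near}.

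This proves \eqref{cover}. By \eqref{decay}, the disks $B_j$ have bounded overlap and lie in $U_n$ for $j\ge n+j_0$, with $j_0$ constant. Moreover $\nu(\mathcal B\cap U_n)\le\area(E_n)$, and $\nu(B_{j+1})\asymp\nu(B_j)$ by (R2). Hence
$$\sum_{j\ge n}\nu(B_j)=O(\nu(B_n)).$$
So these tails decay exponentially. By (R2), $\nu(B_n)=O(\ell_n^\beta)$ for some $\beta>0$. Also by (R2), every $z\in\mathcal B$ near $c$ is a bounded hyperbolic distance from some $B_n$. So the density at $z$ is $O(|z-c|^{\beta-2})$, and the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{siegel}}
We use David's theorem \cite{Da}, in the form stated in \cite{PZ}. If the dilatation $K$ of a Beltrami coefficient satisfies $e^{tK}\in L^1$ for some $t>0$, then the Beltrami equation has a homeomorphic solution in $W^{1,1}_{loc}$. On any domain, two such solutions differ by a conformal map.

Restore the complex structure of $R_f$. By Lemma \ref{extend}, $\Phi^{-1}|_{\partial Y}$ extends to a homeomorphism $H$ from the round disks onto $R_f$, with the stated bound on $K_H$. After a correction by a compactly supported quasi-conformal map, $H^{-1}$ is isotopic to $\Phi$ on $\overline{R_f}$ rel $\partial X\cup V$. Replace $\Phi$ and $\Psi$ by $H^{-1}$ on $R_f$, and modify $\Psi$ on $X$ by lifting the isotopy. Then $\Phi$ and $\Psi$ are still isotopic rel $P$. The map $G=\Phi\circ f\circ\Psi^{-1}$ equals $F$ on $\overline Y$ and $H^{-1}\circ f\circ H$ on the disks.

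Let $\mu$ be the Beltrami coefficient of $H$ on the disks. Pull it back to their iterated preimages in $Y$, and set $\mu=0$ elsewhere. Then $\mu$ is $G$-invariant, and its dilatation satisfies
$$\int_{\Cb}e^{tK}\le O(1)+\int_{\bigcup D_i}e^{tK_H}+\int_{\mathcal B}e^{tK_H\circ F}\,d\nu.$$
By Lemma \ref{extend}, $e^{tK_H}=O(\dist(\cdot,\partial Y)^{-At})$ for some constant $A$. The map $F$ is meromorphic near $\overline{\mathcal B}$. So Lemma \ref{area} and H\"older's inequality show that the right side is finite for small $t$. Let $\zeta$ be the solution given by David's theorem.

Away from the critical points of $G$, the map $\zeta\circ G$ is a local homeomorphism with Beltrami coefficient $\mu$. It is of class $W^{1,1}$ on the side of $Y$, where $G$ is conformal up to the boundary. On a disk $D_i$ it is locally quasi-conformal and injective, so its derivative has $L^1$-norm $O((\int_{D_i}K_H)^{1/2})<\infty$. Being continuous across the circles, it belongs to $W^{1,1}_{loc}$. By the uniqueness part of David's theorem, $\zeta\circ G\circ\zeta^{-1}$ is holomorphic off a finite set, hence rational. Finally, $\zeta\circ\Phi$ is holomorphic in $R_f$. So $(\zeta\circ\Phi,\zeta\circ\Psi)$ is a c-equivalence. \qed

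\section{Herman maps and corollaries}\label{s:cor}

We use the decomposition theorem in the following form.

\begin{thm}[Wang, {\cite[Theorem 2.10 and Section 3]{W}}]\label{wang}
Let $(f,P)$ be a Herman map without Thurston obstructions. There are finitely many Siegel maps $(h_i,P_i)$ without Thurston obstructions such that $(f,P)$ is c-equivalent to a rational map if and only if every $(h_i,P_i)$ is.
\end{thm}

We recall how these maps arise. The sphere is cut along invariant curves in the rotation annuli and finitely many of their preimages. Each piece $S$ is completed to a sphere by attaching disks. An attached disk either becomes part of a rotation disk or contains one marked point. The map $h_i$ is the composition, along a cycle of pieces, of branched coverings $H_S$ between the completed spheres. If $S'$ is the piece following $S$, then $H_S^{-1}(S')\subset S$, and $H_S=f$ on this set. The rotation circles of $h_i$ are the rotation circles of $f$ in its piece, with the same first return maps.

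\begin{proof}[Proof of Theorem \ref{main}]
Assume 1. There is no Thurston obstruction by McMullen's theorem \cite[Appendix B]{McM}, in the marked form \cite[Theorem 5.2]{W}. There is no persistent arc by Proposition \ref{noarc}. So $1\Rightarrow2$, and $2\Rightarrow3$ is trivial.

For Siegel maps, $3\Rightarrow1$ is Theorem \ref{siegel}. Let $(f,P)$ be a Herman map satisfying 3. Suppose that some $h_i$ has a persistent arc between opposite circles. Push this arc off the attached disks, into the piece itself. Then all its iterated lifts under the maps $H_S$ lie in the pieces and are lifts under $f$. So it is a persistent arc of $f$ between opposite circles, a contradiction. Thus each $h_i$ satisfies 3. Theorems \ref{siegel} and \ref{wang} now give 1.

Uniqueness follows from known results. Suppose that the rotation numbers are of bounded type. The rotation circles of any realization are quasi-circles, by Zhang's theorem \cite{Z2} for Siegel disks and Shishikura's surgery \cite{Sh} for Herman rings. So a c-equivalence between two realizations can be chosen quasi-conformal. By \cite[Lemma 7.5]{W}, they are then conjugate by a quasi-conformal map which is holomorphic in the Fatou set. Every critical point in the Julia set is preperiodic or lands on a rotation quasi-circle of bounded type. Lim \cite[Theorem A]{L2} proved that such a map has no invariant line field on its Julia set. So the conjugacy is a M\"obius map.
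\end{proof}

\begin{proof}[Proof of Theorem \ref{one}]
It suffices to show that no persistent arc joins opposite circles. Two circles in one cycle have the same irrational rotation number, so they are not opposite. This settles the case of disks.

Now let $U_i$, $i\in\mathbb Z/p$, be a cycle of annuli, with boundary cycles $C_i^+$ and $C_i^-$. A persistent arc between opposite circles joins some $C_i^+$ to some $C^-_{i+j}$. Its lifts then join $C_i^+$ to $C_{i+j}^-$ for every $i$. Concatenate these arcs with arcs crossing $U_0,U_j,U_{2j},\dots$ and with arcs in their boundaries, until the path first returns to $U_0$. We obtain a closed curve which crosses the core curve of $U_0$ exactly once. This is impossible in the sphere.
\end{proof}

\begin{thebibliography}{McM}

\bibitem[CT1]{CT1} G. Cui and L. Tan, \emph{A characterization of hyperbolic rational maps}, Invent. Math. 183 (2011), 451--516.

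\bibitem[CT2]{CT2} G. Cui and L. Tan, \emph{Hyperbolic-parabolic deformations of rational maps}, Sci. China Math. 61 (2018), 2157--2220.

\bibitem[Da]{Da} G. David, \emph{Solutions de l'\'equation de Beltrami avec $\|\mu\|_\infty=1$}, Ann. Acad. Sci. Fenn. Ser. A I Math. 13 (1988), 25--70.

\bibitem[DH]{DH} A. Douady and J. H. Hubbard, \emph{A proof of Thurston's topological characterization of rational functions}, Acta Math. 171 (1993), 263--297.

\bibitem[DL]{DL} D. Dudko and Y. Luo, \emph{Sierpinski carpet hyperbolic components of disjoint type are bounded}, arXiv:2509.25658.

\bibitem[EF]{EF} G. Estevez and E. de Faria, \emph{Real bounds and quasisymmetric rigidity of multicritical circle maps}, Trans. Amer. Math. Soc. 370 (2018), 5583--5616; arXiv:1511.09056.

\bibitem[L1]{L1} W. R. Lim, \emph{A priori bounds and degeneration of Herman rings with bounded type rotation number}, arXiv:2302.07794.

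\bibitem[L2]{L2} W. R. Lim, \emph{Rigidity of J-rotational rational maps and critical quasicircle maps}, arXiv:2308.07217.

\bibitem[McM]{McM} C. McMullen, \emph{Complex Dynamics and Renormalization}, Ann. of Math. Studies 135, Princeton Univ. Press, 1994.

\bibitem[PZ]{PZ} C. L. Petersen and S. Zakeri, \emph{On the Julia set of a typical quadratic polynomial with a Siegel disk}, Ann. of Math. 159 (2004), 1--52.

\bibitem[Sh]{Sh} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. 20 (1987), 1--29.

\bibitem[W]{W} X. Wang, \emph{A decomposition theorem for Herman maps}, Adv. Math. 267 (2014), 307--359. Statements are numbered as in arXiv:1203.5563.

\bibitem[YZ]{YZ} M. Yampolsky and S. Zakeri, \emph{Mating Siegel quadratic polynomials}, J. Amer. Math. Soc. 14 (2001), 25--78.

\bibitem[Y]{Y} J.-C. Yoccoz, \emph{Il n'y a pas de contre-exemple de Denjoy analytique}, C. R. Acad. Sci. Paris 298 (1984), 141--144.

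\bibitem[Z1]{Z1} G. Zhang, \emph{Dynamics of Siegel rational maps with prescribed combinatorics}, arXiv:0811.3043. See also \emph{Topological characterisation of rational maps with Siegel disks}, Math. Proc. Cambridge Philos. Soc. 172 (2022).

\bibitem[Z2]{Z2} G. Zhang, \emph{All bounded type Siegel disks of rational maps are quasi-disks}, Invent. Math. 185 (2011), 421--466.

\bibitem[Z3]{Z3} G. Zhang, \emph{On David type Siegel disks of the sine family}, arXiv:0812.0431.

\bibitem[Z4]{Z4} G. Zhang, \emph{Polynomial Siegel disks are typically Jordan domains}, arXiv:1208.1881.

\bibitem[ZJ]{ZJ} G. Zhang and Y. Jiang, \emph{Combinatorial characterization of sub-hyperbolic rational maps}, Adv. Math. 221 (2009), 1990--2018.

\end{thebibliography}

\end{document}
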